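\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bS}{\mathbf S}
\newcommand{\op}{\operatorname{op}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hel}{H_{\rm el}}
\newcommand{\out}{{\rm out}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Time--Dependent Born--Oppenheimer Approximation for Metals,
with Exact Non--Adiabatic Transition Probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
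\maketitle

\begin{abstract}
We construct a time--dependent Born--Oppenheimer approximation for nuclei that
collide with a metal at zero temperature, where the electrons have no spectral
gap, and we compute the non--adiabatic transitions.

The nuclear masses are $\eps^{-4}$. The electrons form an infinite Fermi sea and
may interact weakly with one another near the point of impact. We approximate
the full wave function in norm. The nuclei follow the ground state energy
surface, but the electrons leave their ground state. As $\eps\to0$, their
outgoing state converges to an explicit Slater determinant that depends only on
the scattering matrix at the Fermi level along the classical path. The
probability that no transition occurs tends to a Fredholm determinant, which is
less than one unless that matrix is constant along the path.
\end{abstract}

\section{Introduction}

This paper determines, in the limit of heavy nuclei, the wave function of a
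molecular system whose electrons form a Fermi sea. The equation is
\begin{equation}\label{schr}
i\eps^2\,\frac{\partial\Psi}{\partial t}\ =\ H\Psi,\qquad
H\ =\ -\frac{\eps^4}2\,\Delta_X+U(X)+\Hel(X),
\end{equation}
in $L^2(\R^d;\F)$. Here $X$ is the nuclear configuration, $U$ is the direct
potential energy of the nuclei, and $\Hel(X)$ acts in the Hilbert space $\F$ of
the electrons.

If $\Hel(X)$ has an isolated eigenvalue, electrons that start in that level
remain in it, and the nuclei move in the corresponding potential
\cite{H86,ST}. For analytic Hamiltonians, Hagedorn and Joye \cite{HJ1} made this
approximation accurate up to errors $e^{-\gamma/\eps^2}$; see also \cite{MS}.
One of their aims was to find the right states with which to describe
non--adiabatic transitions. They later computed these exponentially small
transitions for one nuclear degree of freedom \cite{HJ2}.

In a metal there is no gap, and the transitions are not small. The reason is a
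count. A collision lasts a time $\eps^{-2}$ in electronic units, so it moves
electrons by energies of order $\eps^2$. About $\eps^{-2}$ electrons visit the
collision region, and a fraction $\eps^2$ of them lie that close to the Fermi
level. The number of electron--hole pairs produced should therefore be of order
one, however heavy the nuclei are.

We prove this and identify the state of the pairs. The result is universal. The
band structure, the coupling to the nuclei and the interaction between the
electrons enter that state only through one unitary matrix $S(X)$, which
describes the scattering of an electron at the Fermi level.

\medskip\noindent{\bf Remarks:}

\smallskip\noindent{\bf 1.}\quad
The answer was anticipated in physics. For a prescribed, slowly varying
potential that acts on independent electrons, the single channel formula
(\ref{abelian}) below goes back to M\"uller-Hartmann, Ramakrishnan and Toulouse
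\cite{MRT}. It was developed for surface scattering in \cite{SG,BN}. Related
determinants for several channels occur in counting statistics \cite{LLL,MA}.
That interacting electrons scatter elastically at the Fermi level is the basis
of local Fermi liquid theory \cite{La,No}. The mean energy loss is what chemists
model by electronic friction \cite{HT,DS}. These works are not mathematically
rigorous.

\smallskip\noindent{\bf 2.}\quad
The closest rigorous results we know are the following. Adiabatic pumping and its
counting statistics are treated for independent electrons in a prescribed field
in \cite{AEGSS,ABGK}. Anderson's orthogonality catastrophe \cite{An}, the static
counterpart of our effect, is studied in \cite{GKM}. The gapless adiabatic
theorems of \cite{AE,TT} concern situations in which the transition probability
tends to zero. Local observables of driven interacting fermions are studied in
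\cite{GLMP}. We know of no earlier norm approximation for quantum nuclei coupled
to a Fermi sea, and of no earlier proof of the limiting transition probabilities
for interacting electrons.

\smallskip\noindent{\bf 3.}\quad
We use several known ideas. Letting the electron state depend on the displacement
from the classical path comes from the multiple scales analysis of
\cite{H86,HJ1}. That weak local interactions between fermions can be summed
uniformly in time is known from \cite{BM,FMU,CMP}. The limiting states belong to
the basic representation of a loop group \cite{CR}. The new part is the analysis
of time integrals of the force in Section \ref{est} and its use in Sections
\ref{err} and \ref{lim}.

\smallskip\noindent{\bf 4.}\quad
The interaction between electrons must be local and smaller than a constant that
does not depend on $\eps$. We exclude electronic bound states, and we work on
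bounded intervals of the time $t$. We reach every order in $\eps$, but we do not
prove exponential accuracy.

\subsection{Hypotheses}

The metal is a gas of fermions with one--electron Hamiltonian $h_0$, filled up to
the energy $0$. The nuclei act on finitely many orthonormal orbitals
$e_1,\dots,e_n$, spin included. The annihilation operator $c(\phi)$ is antilinear
in $\phi$, and $c_j=c(e_j)$. Formally, $\Hel(X)$ is the second quantization of
$h_0$ plus a polynomial $W(X)$ in the $c_j^*$ and $c_j$. Section \ref{series}
gives the precise definition.

\begin{itemize}
\item[{\bf H$_0$}] The matrix $K_{jk}(s)=\la e_j,e^{-ish_0}e_k\ra$ is integrable
over $s\in\R$. For $\operatorname{Im}\zeta\ge0$ we put
$g(\zeta)=i\int_0^\infty e^{i\zeta s}K(s)\,ds$.
\item[{\bf H$_1$}] $W(X)=\sum_{j,k}V_{jk}(X)\,c_j^*c_k+u\,I(X)$. Here $V(X)$ is
Hermitian, $u$ is real, and $I(X)$ is a self-adjoint polynomial that conserves
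the number of electrons. The real function $U$, the matrix $V$ and the
coefficients of $I$ are smooth, and bounded with all their derivatives. For all
real $\omega$ and all $V$ in the closure of $V(\R^d)$, we have
$\det(1+g(\omega)V)\ne0$.
\item[{\bf H$_2$}] $W(X)$ equals a fixed $W_\infty$ on a non-empty, connected,
open set $\Xi\subset\R^d$.
\end{itemize}

\noindent{\bf Remarks:}\quad
1.\quad {\bf H}$_0$ holds for the Laplacian on $\mathbb Z^3$ or on the half space
$\mathbb Z^2\times\mathbb N$ with finitely supported orbitals, and for the
Laplacian on $\R^3$ with Schwartz orbitals.

2.\quad The last condition in {\bf H}$_1$ rules out bound states and threshold
resonances of $h_0+V$. It holds if $\sup\|V\|\,\sup\|g\|<1$, but we do not assume
that $V$ is small.

3.\quad $\Xi$ is the region where the nuclei are out of contact with the
electrons, for example a half space above a surface. A typical model is an
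Anderson impurity whose level is shifted by a projectile:
$W(X)=v(X)(c_1^*c_1+c_2^*c_2)+u\,c_1^*c_1c_2^*c_2$.

\subsection{Summary of the Main Results}

The precise statements are Theorems \ref{main1} and \ref{main2} and Corollary
\ref{cor}. They hold for $|u|\le u_0$, where $u_0>0$ does not depend on $\eps$.

Let the nuclei start in $\Xi$, with the electrons in their ground state $\Omega$.
Up to an error $O(\eps|\ln\eps|)$ in norm, each nuclear wave packet follows a
classical path $a(t)$ on the ground state energy surface. It carries the electron
state that is produced by driving $\Omega$ along that path.

Suppose $a(T)$ lies in $\Xi$ again. Put $\sigma(t)=S(a(0))^*S(a(t))$ on $[0,T]$,
and $\sigma=1$ elsewhere. When energies are measured in units of $\eps^2$, the
outgoing electron state converges to the Fermi sea transformed by the loop
$\sigma$. In particular, the probability of finding the electrons in their ground
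state tends to
\begin{equation}\label{det}
p(\sigma)\ =\ \det\big(1-\Gamma^*\Gamma\big).
\end{equation}
Here $\Gamma$ is the Hankel operator on $L^2(\R_+;\C^n)$ with kernel
$\frac1{2\pi}\int e^{i(\omega+\omega')t}(\sigma(t)-1)\,dt$. The number
$p(\sigma)$ is less than one unless $\sigma\equiv1$. It does not change if the
path is traversed more slowly by a constant factor.

Section \ref{gen} extends the approximation of wave packets to all orders.

\section{Coherent States and Classical Dynamics}\label{coh}

We write $\hbar=\eps^2$ and $\ell=|\ln\hbar|$, and always take $\hbar$ small.
Constants $C$ do not depend on $\hbar$.

In Section \ref{series} we define the energy surface $E(X)$. It is smooth, and
its derivatives of positive order are bounded. For $z=(a,\eta)\in\R^{2d}$, let
$z(t)=(a(t),\eta(t))$ and $\Sigma(t)$ solve
\[
\dot a=\eta,\qquad\dot\eta=-\nabla E(a),\qquad\dot\Sigma=\eta^2/2-E(a),
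\qquad z(0)=z,\quad\Sigma(0)=0 .
\]
For a scalar or $\F$--valued profile $\xi$, set
\[
(G_z\xi)(X)=\hbar^{-d/4}\,e^{i\eta\cdot(X-a)/\hbar}\,\xi\big((X-a)/\eps\big).
\]
The coherent states $\varphi_z=G_z(\pi^{-d/4}e^{-y^2/2})$ satisfy
$(2\pi\hbar)^{-d}\int|\varphi_z\ra\la\varphi_z|\,dz=1$. So every unit vector
$\psi\in L^2(\R^d)$ defines a probability measure
$d\mu_\psi=(2\pi\hbar)^{-d}|\la\varphi_z,\psi\ra|^2dz$.

Let $H_{\rm BO}=-\frac{\hbar^2}2\Delta+E$ and
$\varphi_z(t)=e^{-itH_{\rm BO}/\hbar}\varphi_z$. Then
$\varphi_z(t)=e^{i\Sigma(t)/\hbar}G_{z(t)}\xi$, where
\begin{equation}\label{profile}
i\partial_t\xi=\big(-\tfrac12\Delta_y+E_\eps\big)\xi,\qquad
E_\eps=\hbar^{-1}\big(E(a(t)+\eps y)-E(a(t))-\eps y\cdot\nabla E(a(t))\big).
\end{equation}
The $y$--derivatives of $E_\eps$ of order at least two are bounded uniformly in
$\eps$. Gronwall's inequality for the norms $\|y^\alpha\partial^\beta\xi\|$ shows
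that $\xi$ stays in a bounded subset of Schwartz space on bounded time intervals.
This is the standard propagation of wave packets \cite{H98,CoR}.

\begin{lem}\label{super}
Let $Z\subset\R^{2d}$ be compact, and let $\xi_z$, $z\in Z$, be a measurable
family of $\F$--valued Schwartz functions. Suppose that their seminorms, up to an
order that depends only on $d$, are at most $\delta$. Then for all $t$ and $\psi$,
\[
\Big\|(2\pi\hbar)^{-d}\int_Z\la\varphi_z,\psi\ra\,G_{z(t)}\xi_z\,dz\Big\|
\le C\,\delta\,\|\psi\| .
\]
\end{lem}

\begin{proof}
Decay of the profiles and integration by parts give
$|\la G_{z(t)}\xi_z,G_{z'(t)}\xi_{z'}\ra|\le
C\delta^2(1+|z(t)-z'(t)|/\eps)^{-2d-1}$. The flow preserves volume, so the
integral of this bound over $z'$ is $C\delta^2\hbar^d$. Now apply Schur's test.
\end{proof}

\section{The Expansion of the Electron Field}\label{series}

By {\bf H}$_0$, $K(s)=\int e^{-is\omega}\varrho(\omega)\,d\omega$ with a bounded,
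continuous matrix $\varrho\ge0$. Modes orthogonal to all $e^{ish_0}e_j$ never
couple to anything, and we may discard or add such modes. We therefore take the
one--electron space to be $L^2(\R;\C^n)$, with $h_0$ multiplication by $\omega$
and $e_j(\omega)$ the $j^{\rm th}$ column of $\varrho(\omega)^{1/2}$. Let $P_\pm$
be the projections onto $\pm\omega>0$.

The space $\F$ is the Fock space of particles and holes. Its vacuum $\Omega$ is
annihilated by all $c(P_+\phi)$ and $c^*(P_-\phi)$. We write $N$ for the number
of particles plus holes, and $H_f\ge0$ for their energy. Thus $H_f\Omega=0$ and
$e^{isH_f}c(\phi)e^{-isH_f}=c(e^{ish_0}\phi)$. The letters $r$ and $s$ denote
electronic times, so that $t=\hbar s$.

\medskip\noindent{\bf Series.}\quad
A \emph{letter} $(r,j,-)$ stands for the operator $c(e^{irh_0}e_j)$, and
$(r,j,+)$ stands for its adjoint. A \emph{series} is a sequence
$F=(F_m)_{m\ge0}$, where $F_m$ is a complex measure on the words of $m$ letters,
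such that
\[
\|F\|=\sum_m4^m\,\|F_m\|_{\text{total variation}}<\infty .
\]
Under concatenation of words, the series form a Banach $*$--algebra $\fS$. The
shift $\theta_s$ adds $s$ to every $r$. Integrating the operator products against
$\theta_sF$ gives an operator $\op_sF$ of norm at most $\|F\|$. The map $\op_s$
is a $*$--homomorphism, and $\op_sF=e^{isH_f}(\op_0F)e^{-isH_f}$. We put
$\la F\ra=\la\Omega,\op_sF\,\Omega\ra$.

The \emph{charge} of a word is the number of $+$ signs minus the number of $-$
signs. We identify $c_j$ with the letter $(0,j,-)$. If $O$ is a polynomial in the
$c_j^*$ and $c_j$, written in normal order, and $A\in\fS^n$, then $O[A]$ denotes
the result of substituting $A_j$ for $c_j$.

\medskip\noindent{\bf The field equation.}\quad
Fix a small compact neighborhood of the set of coefficients of $V(X)$ and $I(X)$,
in which the determinant condition of {\bf H}$_1$ still holds. A \emph{path} is a
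smooth function $t\mapsto W(t)$ with coefficients in this neighborhood and with
bounded derivatives, which equals a constant $W_-$ for $t\le t_-$. In a
\emph{family} of paths, $t_-$ is fixed and all derivatives with respect to $t$
and the parameters are bounded. Consider the equation
\begin{equation}\label{field}
A_j(t)=c_j+\sum_k\int_0^\infty K_{jk}(r)\,\theta_{-r}J_k(t-\hbar r)\,dr,\qquad
J_k(t)=\big(i[W(t),c_k]\big)[A(t)] ,
\end{equation}
where measures are integrated setwise. Let $\bU_R(s)$ solve
$i\partial_s\bU_R=(H_f+1_{s>-R}W(\hbar s))\bU_R$, with $\bU_R(s)=e^{-isH_f}$ for
$s\le-R$.

\begin{prop}\label{fieldprop}
There is $u_0>0$ with the following property. If $|u|\le u_0$, then for every
path and all small $\hbar$, equation (\ref{field}) has a unique solution in a
fixed ball. It has charge $-1$, and it satisfies:
\begin{itemize}
\item[i)] $A(t)$ depends only on the $W(t')$ with $t'\le t$. For a family of
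paths, all derivatives of $A$ with respect to $t$ and the parameters are bounded
uniformly in $\hbar$.
\item[ii)] For a constant path $W$, the solution $A^W$ is independent of $t$ and
$\hbar$. In general, $A(t)-A^{W(t)}\to0$ as $\hbar\to0$, uniformly and with all
derivatives.
\item[iii)] The first variation of $A(t)$ is continuous under bounded pointwise
convergence of the variation of the path.
\item[iv)] $\bU_R(s)^*c_j\bU_R(s)\to\op_sA_j(\hbar s)$ in norm as $R\to\infty$.
\end{itemize}
\end{prop}

The proof is in Section \ref{tech}. From now on $|u|\le u_0$.

\medskip\noindent{\bf The electron Hamiltonian.}\quad
For constant $W$, set $\pi_W(O)=\op_0O[A^W]$. By iv), $\pi_W$ is a
representation of the canonical anticommutation relations. It is the M\o ller
morphism \cite{BM,FMU}. In this representation the dynamics with interaction $W$
is generated by $H_f\ge0$, so
\[
\la O\ra_X=\la\Omega,\pi_{W(X)}(O)\,\Omega\ra
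\]
is the ground state expectation for nuclei clamped at $X$. We define
\begin{equation}\label{Hel}
\Hel(X)\ =\ H_f+\pi_{W_\infty}\big(W(X)-W_\infty\big).
\end{equation}
If $W_\infty=0$, this is just $H_f+W(X)$. In all cases $\Hel(X)=H_f$ on $\Xi$,
and $H$ is a bounded perturbation of $-\frac{\hbar^2}2\Delta+H_f$.

In Section \ref{mean} we show that there is a smooth function $\E$ with
\begin{equation}\label{HF}
\nabla\E(X)=\la\nabla W(X)\ra_X,\qquad \E=0\ \text{ on }\Xi .
\end{equation}
This is the Hellmann--Feynman formula for the ground state energy. The energy
surface is $E=U+\E$.

\medskip\noindent{\bf The scattering matrix.}\quad
Let $\phi=f\varrho^{1/2}\mathbf v$, with $f\in C_c^\infty(\R)$ and
$\mathbf v\in\C^n$. Then $\la\phi,e^{ish_0}e_j\ra$ is integrable in $s$. Since
$[W,c(\phi')]=\sum_j\la\phi',e_j\ra[W,c_j]$ for every $\phi'$, Duhamel's formula
and iv) give, for any path,
\begin{equation}\label{out}
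\begin{split}
c^\out(\phi)&:=\lim_{s\to\infty}\,\lim_{R\to\infty}\,
\bU_R(s)^*c(e^{-ish_0}\phi)\,\bU_R(s)\\
&\phantom{:}=c(\phi)+\sum_j\int\la\phi,e^{ish_0}e_j\ra\,\op_sJ_j(\hbar s)\,ds .
\end{split}
\end{equation}
These outgoing operators obey the anticommutation relations.

Take the constant path $W(X)$. Normal order $\op_0J_j$ with respect to $\Omega$,
as described in Section \ref{tool}, and write its term of degree one as
$-i\sum_k\int c(e^{irh_0}e_k)\,d\tau_{jk}(r)$. Put
\[
\mathsf T(X,\omega)=\int e^{-ir\omega}\,d\tau(r),\qquad
S(X,\omega)=1-2\pi i\,\varrho(\omega)^{1/2}\,\mathsf T(X,\omega)\,
\varrho(\omega)^{1/2}.
\]
By (\ref{out}), the term of degree one in $c^\out(\phi)$ is
$c(S(X,\cdot)^*\phi)$. So $S(X,\omega)$ is the amplitude for elastic scattering
of one electron of energy $\omega$ off the interacting ground state. We write
$S(X)=S(X,0)$. It is smooth in $X$ and continuous in $u$. For $u=0$, we recover
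the familiar formula $\mathsf T=V(1+g(\omega)V)^{-1}$.

\begin{lem}\label{heis}
For a path with past value $W_-$, let $\bU(s)$ solve
$i\partial_s\bU=(H_f+\pi_{W_-}(W(\hbar s)-W_-))\bU$, with $\bU(s)=e^{-isH_f}$ in
the distant past. Then
\begin{equation}\label{heis1}
\bU(s)^*\,\pi_{W_-}(O)\,\bU(s)=\op_sO[A(\hbar s)] .
\end{equation}
If also $W(t)=W_-$ for large $t$, and $\bS=\lim_{s\to\infty}e^{isH_f}\bU(s)$, then
$c^\out(\phi)=\bS^*c_-^\out(\phi)\,\bS$, where $c_-^\out$ belongs to the constant
path $W_-$.
\end{lem}

\begin{proof}
Let $\bU_{R,-}$ be $\bU_R$ for the constant path, and write
$\bU_R=\bU_{R,-}\bS_R$ with $R$ large. The generator of $\bS_R(s)$ is
$\bU_{R,-}^*(W(\hbar s)-W_-)\bU_{R,-}$. By iv), it converges boundedly to the
generator of $e^{isH_f}\bU(s)$. Hence $\bS_R(s)\to e^{isH_f}\bU(s)$ in norm. Both
claims follow by inserting $\bU_R=\bU_{R,-}\bS_R$ in iv) and in (\ref{out}).
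\end{proof}

\section{The Main Results}

For $z\in\Xi\times\R^d$, let $\Phi_z(t)$ be the electron state driven along the
classical path:
\[
i\hbar\,\partial_t\Phi_z=\big(\Hel(a(t))-\E(a(t))\big)\Phi_z,\qquad
\Phi_z(0)=\Omega .
\]

\begin{thm}\label{main1}
Assume {\bf H}$_0$--{\bf H}$_2$ and $|u|\le u_0$. Let $T>0$, and let
$Z\subset\Xi\times\R^d$ be compact. For a unit vector $\psi\in L^2(\R^d)$, let
$\Psi(t)$ solve (\ref{schr}) with $\Psi(0)=\psi\otimes\Omega$, and let $\rho(t)$
be the reduced density matrix of the electrons. Then, uniformly in $\psi$ and
$t\in[0,T]$,
\begin{align}
\Big\|\Psi(t)-(2\pi\hbar)^{-d}\int_Z\la\varphi_z,\psi\ra\,
\varphi_z(t)\otimes\Phi_z(t)\,dz\Big\|
&\le C\big(\eps|\ln\eps|+\mu_\psi(Z^c)^{1/2}\big),\label{wave}\\
\Big\|\rho(t)-\int_Z|\Phi_z(t)\ra\la\Phi_z(t)|\,d\mu_\psi(z)\Big\|_{\rm trace}
&\le C\big(\eps|\ln\eps|+\mu_\psi(Z^c)^{1/2}\big).\label{dens}
\end{align}
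\end{thm}

To describe the limit of $\Phi_z$, we rescale energies. Let $\D$ be the unitary
operator with $\D\Omega=\Omega$ and
$\D c(\phi)\D^*=c(\hbar^{1/2}\phi(\hbar\,\cdot))$. Then
$\D H_f\D^*=\hbar H_f$. A matrix function $\sigma(t)$ acts on one--electron
states by multiplying
$\check\phi(t)=(2\pi)^{-1/2}\int e^{-i\omega t}\phi(\omega)\,d\omega$. If
$\sigma$ is unitary and $\sigma-1\in C_c^\infty$, there is a unit vector
$\Omega_\sigma\in\F$, unique up to a phase, that is annihilated by all
$c(\sigma P_+\phi)$ and $c^*(\sigma P_-\phi)$ \cite{CR}.

We call $z$ a \emph{collision} if $a(0)$ and $a(T)$ lie in $\Xi$. For a
collision, we put $\sigma_z(t)=S(a(0))^*S(a(t))$ on $[0,T]$, and $\sigma_z=1$
elsewhere.

\begin{thm}\label{main2}
Assume {\bf H}$_0$--{\bf H}$_2$ and $|u|\le u_0$. Then $S(X)$ is unitary for
every $X$. Moreover, uniformly on compact sets of collisions,
\[
\lim_{\eps\to0}\ \inf_{\vartheta\in\R}\
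\big\|\,\D\,e^{iTH_f/\hbar}\,\Phi_z(T)-e^{i\vartheta}\,\Omega_{\sigma_z}\big\|=0 .
\]
\end{thm}

\begin{cor}\label{cor}
Let the initial state $\psi$ depend on $\eps$, and suppose $\mu_\psi$ converges
weakly to a probability measure $\mu$ supported in a compact set of collisions.
Then, in trace norm,
\[
\D\,e^{iTH_f/\hbar}\rho(T)\,e^{-iTH_f/\hbar}\D^*\ \longrightarrow\
\int|\Omega_{\sigma_z}\ra\la\Omega_{\sigma_z}|\,d\mu(z).
\]
So the laws of the number of pairs and of $H_f/\eps^2$ at time $T$ converge to
the $\mu$--averages of the laws of $N/2$ and $H_f$ in $\Omega_{\sigma_z}$. For
$\sigma=\sigma_z$ and $\Gamma=P_+\sigma P_-$, these laws have the following
properties.
\begin{itemize}
\item[i)] $N/2$ is a sum of independent Bernoulli variables whose parameters are
the eigenvalues of $\Gamma^*\Gamma$. The probability of no transition is
\[
p(\sigma)=\det(1-\Gamma^*\Gamma)\ \le\
\exp\Big(-\frac1{8\pi^2}\iint
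\frac{\|\sigma(t)-\sigma(t')\|_{\rm HS}^2}{(t-t')^2}\,dt\,dt'\Big).
\]
\item[ii)] The mean of $H_f$ is
$\frac1{4\pi}\int\|\dot\sigma(t)\|_{\rm HS}^2\,dt$.
\item[iii)] Suppose $S(X)=\operatorname{diag}(e^{2i\delta_k(X)})$ with smooth
$\delta_k$, and let
$\hat\delta_k(\omega)=\int_0^Te^{i\omega t}(\delta_k(a(t))-\delta_k(a(0)))\,dt$.
Then the law of $H_f$ is compound Poisson, with intensity
$\pi^{-2}\sum_k\omega|\hat\delta_k(\omega)|^2d\omega$ on $\R_+$. In particular,
\begin{equation}\label{abelian}
p(\sigma)=\exp\Big(-\frac1{\pi^2}\sum_k\int_0^\infty
\omega\,|\hat\delta_k(\omega)|^2\,d\omega\Big).
\end{equation}
\end{itemize}
\end{cor}

If $\varrho(0)=0$, then $S=1$, and the usual approximation holds to leading
order. Now take the Anderson impurity with spin independent $h_0$ and
$\varrho(0)>0$. At $u=0$ it has $S=(1+\overline{g(0)}v)/(1+g(0)v)$, which is
injective in $v$. By continuity in $u$, a collision along which $v$ varies has
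$p(\sigma)<1$ for all small $u$.

The proofs rest on one observation. Changing the classical path changes the
electron state through a time integral of the force, taken over an electronic
time $1/\hbar$. We show that this integral has size $|\ln\hbar|$ once the ground
state force is subtracted. The electron state then varies little across a wave
packet, which gives Theorem \ref{main1}. For a completed collision the integral
has a limit, and this limit is quadratic in the fields. Contracting the path to a
point then gives Theorem \ref{main2}.

\section{Structure and Estimates of the Integrated Force}\label{est}

\subsection{The Toolbox}\label{tool}

Each letter is the sum of an operator that creates an excitation and one that
removes an excitation. By Wick's theorem, a word of length $m$ is a sum of at
most $3^m$ normal ordered monomials. Their coefficients are, up to sign, vacuum
expectations of subwords, so they have modulus at most one. Hence
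\begin{equation}\label{wick}
\op_0F=\la F\ra+\sum_{p+q\ge1}\int b_1^*\cdots b_p^*\,b_{p+1}\cdots b_{p+q}\
d\mu_{pq},\qquad\|\mu_{pq}\|\le(3/4)^{p+q}\|F\| .
\end{equation}
Each $b$ is of the form $c(P_+e^{irh_0}e_j)$ or $c^*(P_-e^{irh_0}e_j)$, and
$\mu_{pq}$ is linear in $F$. We call $p+q$ the degree.

Let $b^\kappa$ be obtained from $b$ by restricting its one--electron function to
$|\omega|\le\kappa$, and let $\Pi_\kappa$ be the projection onto $H_f\le\kappa$.
Since $\varrho$ is bounded,
\begin{gather}
\|b^\kappa\|\le\min(1,C\kappa)^{1/2},\qquad
b\,\Pi_\kappa=\Pi_\kappa\,b^\kappa\,\Pi_\kappa,\label{pauli}\\
\int\|e^{isH_f}b\,e^{-isH_f}\Phi\|^2\,ds\le C\,\|N^{1/2}\Phi\|^2 .\label{kato}
\end{gather}
The last bound follows from Plancherel's theorem.

For piecewise smooth $F\in L^1(\R;\fS)$, we study
\[
Y(F)=\int\big(\op_sF(\hbar s)-\la F(\hbar s)\ra\big)\,ds=\sum_{p+q\ge1}Y_{pq}(F),
\]
where the sum comes from (\ref{wick}). We use a Littlewood--Paley decomposition
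in $t$. For any integer $l_0$, we have $F=\sum_{l\ge l_0}F^l$, where the Fourier
transform of $F^l$ is supported in $[-2^l,2^l]$, and
\[
\|F^{l_0}\|_{L^1}\le C\|F\|_{L^1},\qquad
\|F^l\|_{L^1}\le C_k\,2^{-kl}\,\Var F^{(k-1)}\quad(l>l_0,\ k\ge1).
\]
Here $\Var$ is the total variation in $t$. We take $l_0=0$ unless we say
otherwise.

The operator $Y_{pq}(F^l)$ changes $H_f$ by at most $\hbar2^l$. So on the range
of $\Pi_{\hbar R}$, every factor $b$ or $b^*$ may be cut off at
$\kappa=\hbar(R+2^l)$. By (\ref{pauli}),
\begin{equation}\label{soft}
\|Y_{pq}(F^l)\,\Pi_{\hbar R}\|\le\hbar^{-1}(3/4)^{p+q}\,\|F^l\|_{L^1}\,
\min\big(1,C\hbar(R+2^l)\big)^{(p+q)/2}.
\end{equation}
A pure creation operator is determined by its action on $\Omega$. So if $q=0$,
the factors may be cut off at $\hbar2^l$ on every vector. For $p\ge2$, this gives
\begin{equation}\label{create}
\|Y_{p0}(F^l)\|\le C\hbar^{-1}(3/4)^{p}\,\|F^l\|_{L^1}\,\min(1,\hbar2^l).
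\end{equation}
Taking adjoints gives the same bound for $Y_{0p}$.

\begin{lem}\label{bound}
Let $F$ have charge $0$, with $\|F\|_{L^1}+\Var F\le1$. Then for every $k\ge0$,
\[
\|(N+1)^kY(F)\Phi\|\le C_k\,\ell\,\|(N+1)^{k+1}\Phi\| .
\]
If also $\Var F'\le1$, the factor $\ell$ can be omitted.
\end{lem}

\begin{proof}
Only even degrees occur. Summing (\ref{create}) with $\|F^l\|_{L^1}\le C2^{-l}$
gives $\|Y_{p0}\|+\|Y_{0p}\|\le C(3/4)^p\ell$. If
$\|F^l\|_{L^1}\le C2^{-2l}$, the same sum has no factor $\ell$.

If $p,q\ge1$, write $F(t)=\int_{-\infty}^tdF$. This reduces $Y_{pq}$ to integrals
of fixed monomials over half lines in $s$. Apply (\ref{kato}) and the
Cauchy--Schwarz inequality to the first and last factors, and bound the other
factors by one. We obtain
\[
|\la\Phi',Y_{pq}\Phi\ra|\le C(3/4)^{p+q}\,\Var F\,
\|N^{1/2}\Phi'\|\,\|N^{1/2}\Phi\| .
\]
Since $Y_{pq}$ changes $N$ by exactly $p-q$, the weights cost a factor
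$C(p+q)^{k+1}$. The sum over $p$ and $q$ converges.
\end{proof}

\begin{lem}\label{kubo}
Let $F\in L^1(\R;\fS)$ and $O\in\fS$ have charge $0$, with
$\Var F+\Var F'\le1$ and $\|O\|\le1$. Then
$|\la\Omega,[Y(F),\op_sO]\,\Omega\ra|\le C\hbar\ell$, with $C$ independent of $s$
and of $\|F\|_{L^1}$.
\end{lem}

\begin{proof}
The vectors $Y(F^l)\Omega$ and $Y(F^l)^*\Omega$ are orthogonal to $\Omega$, have
energy at most $\hbar2^l$, and are bounded by (\ref{create}). By (\ref{wick}) and
(\ref{pauli}), $\|\Pi_\kappa(\op_sO-\la O\ra)\Omega\|\le C\min(1,\kappa)$, and
the same holds for $O^*$. So $F^l$ contributes at most
$C\hbar^{-1}\|F^l\|_{L^1}\min(1,\hbar2^l)^2$. Letting $l_0\to-\infty$, we get the
bound
\[
C\hbar^{-1}\sum_{l\in\mathbb Z}\min(2^{-l},2^{-2l})\,\min(1,\hbar2^l)^2
\le C\hbar\ell .\qedhere
\]
\end{proof}

\subsection{The Mean Force}\label{mean}

\begin{prop}\label{force}
Let $x(t)$ be a family of curves in $\R^d$, constant for $t\le t_-$, with $x$ and
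all its derivatives bounded. Let $A$ belong to the path $W(x(t))$, and let $O$ be
a polynomial of charge $0$. Then $\la O[A(t)]\ra-\la O\ra_{x(t)}$ and all its
derivatives with respect to the parameters are $O(\hbar\ell)$, uniformly for
bounded $t$.
\end{prop}

\begin{proof}
Fix $t=\hbar s$, and interpolate by the paths
\[
W_\lambda(t')=W\big(x(t)+\lambda(x(t')-x(t))\big),\qquad0\le\lambda\le1 .
\]
The difference we must estimate is
$\int_0^1\partial_\lambda\la O[A_\lambda(t)]\ra\,d\lambda$.

Choose $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. By Proposition
\ref{fieldprop} iii), the integrand is the limit as $L\to\infty$ of the first
variation in the direction $\chi(t'/L)\,\partial_\lambda W_\lambda(t')$. This
direction vanishes in the distant past. So (\ref{heis1}) and Duhamel's formula
show that the variation equals
\[
i\,\la\Omega,[Y(F),\op_sO[A_\lambda(t)]]\,\Omega\ra,\qquad
F(t')=1_{t'\le t}\,\chi(t'/L)\,(\partial_\lambda W_\lambda(t'))[A_\lambda(t')] .
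\]
Since $\partial_\lambda W_\lambda(t)=0$, the function $F$ is continuous at
$t'=t$. Both $W_\lambda$ and $A_\lambda$ are constant for $t'\le t_-$. Hence
$\Var F+\Var F'$ is bounded uniformly in $L\ge1$ and $\hbar$, and Lemma
\ref{kubo} applies. The same is true after differentiating in the parameters.
These bounds are uniform in $L$, so they pass to the limit.
\end{proof}

We can now prove (\ref{HF}). Let $x(t)$ be a closed curve that rests at a point
of $\Xi$ for large $|t|$. By (\ref{heis1}) and Proposition \ref{force}, the final
energy of the driven electrons is
\[
0\ \le\ \la\bS\Omega,H_f\,\bS\Omega\ra
=\int\big\la\dot x(t)\cdot\nabla W(x(t))[A(t)]\big\ra\,dt
=\oint\la\nabla W(X)\ra_X\cdot dX+O(\hbar\ell).
\]
So the line integral is nonnegative. Reversing the curve shows that it is zero.
This is the passivity argument of \cite{PW}. Thus $\la\nabla W\ra_X$ is a
gradient. It vanishes on the connected set $\Xi$, which proves (\ref{HF}). It is
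bounded with all its derivatives, by Proposition \ref{fieldprop} i).

\subsection{The Driven Electron State}

Choose $\delta>0$ so that $a+w\in\Xi$ whenever $|w|\le\delta$ and $z$ is near
$Z$. Let $\bV(t,z,w)$ solve
\[
i\hbar\,\partial_t\bV=(\Hel-\E)(a(t)+w)\,\bV,\qquad\bV(0,z,w)=1 .
\]
Thus $\Phi_z(t)=\bV(t,z,0)\Omega$. Below, $\partial$ denotes the derivative with
respect to one component of $(z,w)$.

\begin{prop}\label{driven}
We have $\partial\bV=-i\bV B$, where $B$ is bounded and self-adjoint. Uniformly
for $t\in[0,T]$, $z$ near $Z$, and $|w|\le\delta$,
\begin{equation}\label{Bbound}
\|(N+1)^k(\partial^\alpha B)\Phi\|\le C_{k,\alpha}\,\ell\,\|(N+1)^{k+1}\Phi\|,
\qquad
\|\partial^\alpha\bV\,\Omega\|\le C_\alpha\,\ell^{|\alpha|}.
\end{equation}
The operators $\bV$, $B$ and their derivatives preserve the domain of $H_f$.
\end{prop}

\begin{proof}
Continue the curve $x(t)=a(t)+w$ smoothly to all times, so that it stays in $\Xi$
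for $t\le0$ and is constant for large $|t|$. Let
$F(t)=\big(\partial W(x(t))\big)[A(t)]$. By (\ref{heis1}) and Duhamel's formula,
\[
B=Y(1_{[0,t]}F)+\hbar^{-1}\int_0^t
\big(\la F(t')\ra-\partial\E(x(t'))\big)\,dt' .
\]
Lemma \ref{bound} bounds the first term and its derivatives. By (\ref{HF}) and
Proposition \ref{force}, the second term and its derivatives are $O(\ell)$. This
proves the first inequality. The second follows because $\partial^\alpha\bV$ is
$\bV$ times a sum of products of at most $|\alpha|$ factors $\partial^\beta B$.

Finally, $\bV^*\Hel(x(t))\bV-H_f$ is the time integral of
$\bV^*\frac{d}{dt}\Hel(x(t))\,\bV$. So for fixed $\hbar$, the commutator
$[H_f,\bV]$ is bounded and smooth in the parameters. This gives the last claim.
\end{proof}

\section{Error Bounds}\label{err}

In this section we prove Theorem \ref{main1}. Let $\chi\in C_c^\infty(\R^d)$ be
supported in $|w|<\delta$ and equal to $1$ near $0$. Put
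\[
\Theta_z(w,t)=\chi(w)\,\bV(t,z,w)\,\Omega,\qquad
\Psi_z(X,t)=\varphi_z(X,t)\,\Theta_z(X-a(t),t).
\]
The factor $\varphi_z$ solves the nuclear equation exactly. For each $w$, the
factor $\Theta_z$ solves the electron equation exactly. What remains is
\begin{equation}\label{resid}
(i\hbar\partial_t-H)\Psi_z
=i\hbar\,\big((-i\hbar\nabla-\eta(t))\varphi_z\big)\cdot\nabla_w\Theta_z
+\frac{\hbar^2}2\,\varphi_z\,\Delta_w\Theta_z .
\end{equation}
The operator $-i\hbar\nabla-\eta(t)$ acts on profiles as $-i\eps\nabla_y$. By
(\ref{Bbound}), each $y$--derivative that falls on $\Theta_z(\eps y,t)$ costs a
factor $\eps\ell\le C$. So (\ref{resid}) equals $G_{z(t)}$ applied to a profile
whose Schwartz seminorms are $O(\hbar\,\eps\ell)$. In the same way,
$\Psi_z(t)-\varphi_z(t)\otimes\Phi_z(t)$ has a profile whose seminorms are
$O(\eps\ell)$.

Multiply by $(2\pi\hbar)^{-d}\la\varphi_z,\psi\ra$ and integrate over $Z$. By
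Lemma \ref{super}, the superposition of the $\Psi_z$ solves (\ref{schr}) with a
residual of norm $O(\hbar\,\eps\ell)$. By Duhamel's formula, it stays within
$C\eps\ell$ of the exact solution with the same initial value. By Lemma
\ref{super} again, it also stays within $C\eps\ell$ of the integral in
(\ref{wave}), which we call $\Psi'(t)$. Finally, $\Psi'(0)=\psi_Z\otimes\Omega$,
where
\[
\psi_Z=(2\pi\hbar)^{-d}\int_Z\la\varphi_z,\psi\ra\,\varphi_z\,dz,\qquad
\|\psi-\psi_Z\|\le\mu_\psi(Z^c)^{1/2}.
\]
This proves (\ref{wave}).

Now let $O$ be an operator on $\F$ with $\|O\|\le1$. Since the nuclear evolution
is unitary,
\[
\la\Psi',O\Psi'\ra=(2\pi\hbar)^{-2d}\iint_{Z\times Z}
\la\psi,\varphi_{z'}\ra\la\varphi_{z'},\varphi_z\ra\la\varphi_z,\psi\ra\,
\la\Phi_{z'},O\Phi_z\ra\,dz\,dz' .
\]
We have $|\la\varphi_{z'},\varphi_z\ra|=e^{-|z-z'|^2/4\hbar}$, and
$\|\Phi_{z'}-\Phi_z\|\le C\ell|z-z'|$ by (\ref{Bbound}). By Schur's test,
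replacing $\Phi_{z'}$ by $\Phi_z$ costs $C\eps\ell$. The $z'$ integral then
produces $\la\psi_Z,\varphi_z\ra$, and replacing $\psi_Z$ by $\psi$ costs
$\mu_\psi(Z^c)^{1/2}$. The result is $\int_Z\la\Phi_z,O\Phi_z\ra\,d\mu_\psi$.
Taking the supremum over $O$ and using (\ref{wave}) proves (\ref{dens}).\qed

\section{The Limit at the Fermi Level}\label{lim}

\subsection{The Limit of the Integrated Force}

For a matrix function $m\in C_c^\infty(\R)$, let $Q(m)$ be the normal ordered
second quantization of multiplication by $m(t)$. The kernel of $P_+mP_-$ is the
restriction of a Schwartz function of $\omega-\omega'$ to a quadrant, so this
operator is trace class. Therefore $Q(m)$ is the sum of a bounded operator and of
an operator that commutes with $N$ and is bounded by $\|m\|_\infty N$. Also
$[Q(m),c(\phi)]=-c(m^*\phi)$.

\begin{lem}\label{limit}
Let $F_\hbar$ be bounded in the Sobolev space $W^{3,1}(\R;\fS)$, and let
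$F_\hbar\to F_0$ in $L^1$.
\begin{itemize}
\item[i)] Suppose the charge is $0$ and $F_0\in C_c^\infty$. Write the degree two
part of $\op_0F_0(t)$ as
$\sum_{j,k}\int:\!c^*(e^{irh_0}e_j)\,c(e^{ir'h_0}e_k)\!:d\nu_{jk}$, and let
$M(t)$ be the total mass of $\nu$. Then for all $\Phi$ in the domain of $N$,
\[
\D Y(F_\hbar)\D^*\Phi\to Q(m)\Phi,\qquad
m(t)=2\pi\,\varrho(0)^{1/2}M(t)\,\varrho(0)^{1/2}.
\]
\item[ii)] Suppose the charge is $-1$. Write the degree one part of
$\op_0F_0(t)$ as $\sum_j\int c(e^{irh_0}e_j)\,d\nu_j$, and let $M(t)\in\C^n$ be
the total mass of $\nu$. Then on the range of every $\Pi_R$,
\[
\hbar^{1/2}\D Y(F_\hbar)\D^*\to c(\phi),\qquad
\check\phi(t)=\sqrt{2\pi}\,\varrho(0)^{1/2}\,\overline{M(t)} .
\]
The adjoints converge there as well.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Phi$ lie in the range of $\Pi_R$, so that $\D^*\Phi$ lies in the range of
$\Pi_{\hbar R}$. We sum (\ref{soft}) using $\|F^l\|_{L^1}\le C2^{-3l}$. The terms
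of degree at least four in i) contribute $O(\hbar)$. So do the terms of degree at
least three in ii), after multiplication by $\hbar^{1/2}$.

For the remaining terms, note that
$\D c(e^{ish_0}e_j)\D^*=c(\hbar^{1/2}e^{i\hbar s\omega}e_j(\hbar\omega))$. In i),
the quadratic term is thus the normal ordered second quantization of the kernel
\[
\varrho(\hbar\omega)^{1/2}\Big(\int e^{it(\omega-\omega')}
\int e^{i\hbar(r\omega-r'\omega')}\,d\nu_{\hbar,t}(r,r')\,dt\Big)
\varrho(\hbar\omega')^{1/2},
\]
where $\nu_{\hbar,t}$ belongs to $F_\hbar(t)$. This converges pointwise to the
kernel of $m$, and it is bounded by $C(1+|\omega-\omega'|)^{-2}$.

Suppose that $\Phi$ also has bounded $N$. Only the region where $|\omega|\le R$,
$|\omega'|\le R$ or $\omega\omega'<0$ acts on $\Phi$. On that region the kernels
converge in Hilbert--Schmidt norm, by dominated convergence. This proves i) on a
core for $N$. The bound without $\ell$ in Lemma \ref{bound} extends it to the
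domain of $N$.

In ii), the linear term is $c(\phi_\hbar)$. By the same computation,
$\phi_\hbar\to\phi$ pointwise and $|\phi_\hbar(\omega)|\le C(1+|\omega|)^{-1}$.
So $\phi_\hbar\to\phi$ in $L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\noindent{\bf The outgoing fields.}\quad
Consider a path $W(x(t))$. For $f\in C_c^\infty(\R)$ and $\mathbf v\in\C^n$, put
\[
\phi^\hbar(\omega)=\hbar^{-1/2}f(\omega/\hbar)\,\varrho(\omega)^{1/2}\mathbf v,
\qquad\phi^0=f\,\varrho(0)^{1/2}\mathbf v .
\]
By (\ref{out}), $c^\out(\phi^\hbar)=c(\phi^\hbar)+\hbar^{1/2}Y(F_\hbar)$, where
\[
F_\hbar(t)=\sum_j k_j^\hbar(t)\,J_j(t),\qquad
k^\hbar(t)=\int\overline{f(\omega)}\,e^{it\omega}\,
\mathbf v^*\varrho(\hbar\omega)\,d\omega .
\]
The row vector $k^\hbar$ is an average of translates by $\hbar r$ of one Schwartz
function, with the integrable weight $\mathbf v^*K(r)/2\pi$. So it is bounded in
$W^{3,1}$, and it converges in $L^1$ to
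$\sqrt{2\pi}\,\check\phi^0(t)^*\varrho(0)^{1/2}$. By Proposition \ref{fieldprop},
$J(t)$ has bounded derivatives and converges to its static value at $x(t)$. Lemma
\ref{limit} ii) and the definition of $S$ now give
\begin{equation}\label{outlim}
\D\,c^\out(\phi^\hbar)\,\D^*\ \longrightarrow\ c\big(S(x(\cdot))^*\phi^0\big).
\end{equation}
These operators are uniformly bounded. So they and their adjoints converge
strongly on all of $\F$.

Apply this to a constant path $W(X)$. The anticommutation relations pass to the
limit, so $S(X)^*$ is isometric on the range of $\varrho(0)$. It maps this range
into itself, and it is the identity on $\ker\varrho(0)$. Hence $S(X)$ is unitary.

\medskip\noindent{\bf Contraction of the path.}\quad
Let $z$ be a collision. Since $\Xi$ is connected, we can continue $a(t)$ inside
$\Xi$ to a smooth curve $x(t)$ that rests at a point $X_0\in\Xi$ for large $|t|$.
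For $0\le\lambda\le1$, let $\bS_\lambda$ be the operator of Lemma \ref{heis} for
the path $W_\lambda(t)=W(X_0+\lambda(x(t)-X_0))$. Then $\bS_0=1$, and
$e^{iTH_f/\hbar}\Phi_z(T)=\bS_1\Omega$ up to a phase.

By (\ref{heis1}),
$\partial_\lambda\bS_\lambda=-i\bS_\lambda(Y(F_\lambda)+\text{a real number})$,
where $F_\lambda=(\partial_\lambda W_\lambda)[A_\lambda]$. We remove the real
number by a change of phase, conjugate by $\D$, and call the result
$\widetilde\bS_\lambda$. Thus
\[
\partial_\lambda\widetilde\bS_\lambda=-i\,\widetilde\bS_\lambda Y_\lambda,\qquad
Y_\lambda=\D\,Y(F_\lambda)\,\D^* .
\]
The function $F_\lambda$ is smooth and has compact support in $t$. It converges
with all derivatives as $\hbar\to0$. By Lemma \ref{limit} i),
$Y_\lambda\to Q(m_\lambda)$ on the domain of $N$. Here $m_\lambda\in C_c^\infty$
is smooth in $\lambda$, and it is Hermitian because $Y_\lambda$ is symmetric.

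Define unitary operators $\mathbf G_\lambda$ and unitary matrices
$\tilde\sigma_\lambda(t)$ by
\[
\partial_\lambda\mathbf G_\lambda=-i\,\mathbf G_\lambda Q(m_\lambda),\qquad
\partial_\lambda\tilde\sigma_\lambda=-i\,\tilde\sigma_\lambda m_\lambda,\qquad
\mathbf G_0=1,\quad\tilde\sigma_0=1 .
\]
By the structure of $Q(m)$, the $\mathbf G_\lambda$ exist and preserve the domain
of $N$, as do their adjoints. They satisfy
$\mathbf G_\lambda^*c(\phi)\mathbf G_\lambda=c(\tilde\sigma_\lambda^*\phi)$. For
$\Phi$ in the domain of $N$,
\[
(\widetilde\bS_1-\mathbf G_1)\Phi
=-i\int_0^1\widetilde\bS_\lambda\big(Y_\lambda-Q(m_\lambda)\big)
\mathbf G_\lambda^*\mathbf G_1\Phi\,d\lambda .
\]
The integrand is bounded by Lemma \ref{bound}, and it tends to zero. So
$\widetilde\bS_1\to\mathbf G_1$ strongly. In particular,
$\widetilde\bS_1\Omega\to\mathbf G_1\Omega=\Omega_{\tilde\sigma_1}$.

\medskip\noindent{\bf Identification of the loop.}\quad
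Lemma \ref{heis} gives $\bS_1c^\out(\phi^\hbar)=c_-^\out(\phi^\hbar)\bS_1$. We
conjugate by $\D$ and use (\ref{outlim}) on both sides. In the limit,
\[
c\big(S(x(\cdot))^*\phi^0\big)
=\mathbf G_1^*\,c\big(S(X_0)^*\phi^0\big)\,\mathbf G_1
=c\big(\tilde\sigma_1^*S(X_0)^*\phi^0\big).
\]
So $S(x(t))^*=\tilde\sigma_1(t)^*S(X_0)^*$ on the range of $\varrho(0)$. Both
sides are the identity on $\ker\varrho(0)$. Since $S$ is constant on $\Xi$, we
conclude that $\tilde\sigma_1=\sigma_z$. This proves the theorem for fixed $z$.

\medskip\noindent{\bf Uniformity.}\quad
The $z$--derivative of $W(a(t))$ vanishes near $t=0$ and $t=T$. So
$\partial_z\bS_1=-i\bS_1(Y(F)+\text{a real number})$, with $F$ smooth and
supported in $[0,T]$. By Lemma \ref{bound}, the projection onto $\bS_1\Omega$ is
locally Lipschitz in $z$, uniformly in $\hbar$. The convergence is therefore
locally uniform, and the projection onto $\Omega_{\sigma_z}$ is continuous in
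$z$.\qed

\subsection{Proof of Corollary \ref{cor}}

Collisions form an open set. Let $Z$ be a compact neighborhood of the support of
$\mu$ in this set. Then $\mu_\psi(Z^c)\to0$. The convergence in trace norm follows
from (\ref{dens}), Theorem \ref{main2}, and the continuity just proved.

The rest consists of standard facts about the states $\Omega_\sigma$; see
\cite{CR}. The homotopy $\tilde\sigma_\lambda$ shows that $P_-\sigma P_-$ has
index zero. Let $\gamma_k$ be the singular values of $\Gamma$. The normal form for
a pair of projections gives
\[
\Omega_\sigma=\prod_k\Big(\sqrt{1-\gamma_k^2}+\gamma_k\,c^*(f_k)\,c(g_k)\Big)
\Omega
\]
up to a phase, with orthonormal $f_k$ in the range of $P_+$ and $g_k$ in the
range of $P_-$. This gives the law of $N/2$. It also gives
$p(\sigma)\le e^{-\|\Gamma\|_{\rm HS}^2}$, where
$2\|\Gamma\|_{\rm HS}^2=\|[P_-,\sigma]\|_{\rm HS}^2$. In the variable $t$, the
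kernel of this commutator is $(\sigma(t)-\sigma(t'))/(2\pi i(t-t'))$ up to sign.
This proves i). Reflecting $\omega'$ gives the form (\ref{det}).

The kernel of $\sigma-1$ is $\hat\sigma(\omega-\omega')/2\pi$, where
$\hat\sigma(\nu)=\int e^{i\nu t}(\sigma-1)\,dt$. Integrating $|\omega|$ times its
squared norm over $\omega\omega'<0$ gives the mean energy
$(8\pi^2)^{-1}\int\nu^2\|\hat\sigma(\nu)\|_{\rm HS}^2\,d\nu$. This is ii).

In case iii), $\sigma=e^{im}$ with $m$ real, diagonal and compactly supported, and
$\Omega_\sigma=e^{iQ(m)}\Omega$. For diagonal $m$, the operators $Q(m)$ are free
Bose fields with vacuum variance
$(4\pi^2)^{-1}\sum_k\int_0^\infty\omega|\hat m_k(\omega)|^2d\omega$, and $H_f$
generates their translations in $t$. So $\Omega_\sigma$ is a coherent state of
these bosons. Its quanta form a Poisson process with the stated intensity.\qed

\section{Generalizations}\label{gen}

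For a single wave packet, the approximation can be carried to every order. Fix
$z\in\Xi\times\R^d$ and a Schwartz function $\xi^0$. This includes all the
semiclassical wave packets of \cite{H98}. Write $\bV(t,w)=\bV(t,z,w)$, and define
the vector of operators $B(t,w)$ by $\nabla_w\bV=-i\bV B$. Expand
\[
\mathcal H=\tfrac12\big(-i\nabla_y-\eps B(t,\eps y)\big)^2+E_\eps(t,y)
\ \sim\ \sum_{j\ge0}\eps^j\,\mathcal H_j
\]
by Taylor expanding $B$ at $w=0$ and $E$ at $a(t)$. The Taylor coefficients of
$B$ are treated as given. The leading term $\mathcal H_0$ is the scalar quadratic
Hamiltonian $-\frac12\Delta_y+\frac12\,y\cdot E''(a(t))\,y$. Define $\xi_j$ by
\[
i\partial_t\xi_j=\mathcal H_0\,\xi_j+\sum_{k=1}^j\mathcal H_k\,\xi_{j-k},\qquad
\xi_0(0)=\xi^0\otimes\Omega,\qquad\xi_j(0)=0\quad(j\ge1).
\]

\begin{thm}
Assume {\bf H}$_0$--{\bf H}$_2$ and $|u|\le u_0$. For every $k$, uniformly for
$t\in[0,T]$,
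\[
\Big\|e^{-itH/\hbar}\big(G_z\xi^0\otimes\Omega\big)
-e^{i\Sigma(t)/\hbar}\,G_{z(t)}\Big[\chi(\eps y)\,\bV(t,\eps y)
\sum_{j=0}^k\eps^j\xi_j(y,t)\Big]\Big\|
\le C_k\,(\eps|\ln\eps|)^{k+1}.
\]
\end{thm}

\begin{proof}
As in (\ref{profile}), the function
$e^{i\Sigma/\hbar}G_{z(t)}[\bV(t,\eps y)\,\xi]$ solves (\ref{schr}) in the region
$|\eps y|<\delta$ exactly when $i\partial_t\xi=\mathcal H\xi$ there.

We work with the seminorms $\|(N+1)^my^\alpha\partial_y^\beta\xi\|$. The
propagator of $\mathcal H_0$ is continuous for these seminorms. The operator
$\mathcal H_j$ is a polynomial in $y$ and $\nabla_y$. Each of its coefficients
contains at most $\min(j,2)$ factors $\partial^\alpha B$. By (\ref{Bbound}) and
induction, all seminorms of $\xi_j$ are $O(\ell^j)$. All the vectors take values
in the domain of $H_f$, by Proposition \ref{driven}.

Insert the truncated sum in $i\partial_t-\mathcal H$. The terms of order up to $k$
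cancel. The other terms, including the Taylor remainders, are
$O((\eps\ell)^{k+1})$ by (\ref{Bbound}). Terms that contain a derivative of
$\chi$ are supported where $|y|\ge c/\eps$, so they are smaller than any power of
$\eps$. The same holds for the effect of $\chi$ at $t=0$. Duhamel's formula
completes the proof.
\end{proof}

\section{Technicalities}\label{tech}

It remains to prove Proposition \ref{fieldprop}.

\medskip\noindent{\bf The linear part.}\quad
Let $\mathcal X$ be the space of bounded continuous functions $\R\to\fS^n$, and
put
\[
(\mathbf KF)(t)=\int_0^\infty K(r)\,\theta_{-r}F(t-\hbar r)\,dr .
\]
Since $i[W,c]=-iVc+iu[I,c]$, equation (\ref{field}) reads
\begin{equation}\label{fix}
(1+i\mathbf KV)A=c+u\,\mathbf K\big(i[I,c]\big)[A].
\end{equation}

For a constant admissible $V$, the matrix $1+g(\zeta)V$ is invertible on the real
axis by {\bf H}$_1$. It is invertible for $\operatorname{Im}\zeta>0$ because
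$h_0+V$ is self-adjoint. The Paley--Wiener theorem \cite[Chapter 2]{GLS} states
that under exactly this condition there is $R_V\in L^1(\R_+)$ with
\[
(1+g(\zeta)V)^{-1}=1+\int_0^\infty e^{i\zeta r}R_V(r)\,dr .
\]
Inversion is continuous in a Banach algebra, so $V\mapsto R_V\in L^1$ is
continuous and has compact range. For a path, define
\[
(\mathbf RF)(t)=F(t)+\int_0^\infty R_{V(t)}(r)\,\theta_{-r}F(t-\hbar r)\,dr .
\]
If $V$ is constant, $\mathbf R$ is the inverse of $1+i\mathbf KV$. In general, the
two products of these operators differ from $1$ only because $V$ is evaluated at
times $t-\hbar r$ instead of $t$. By compactness in $L^1$ and uniform continuity
of the path, the norms of these differences tend to zero with $\hbar$. So for
small $\hbar$, a Neumann series inverts $1+i\mathbf KV$. The inverse has norm at
most $C_0=2(1+\sup_V\|R_V\|_{L^1})$, a constant that does not depend on the path.

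\medskip\noindent{\bf The fixed point.}\quad
Apply this inverse to (\ref{fix}). We have $\|c\|=4$, and the last term of
(\ref{fix}) is $u$ times a polynomial in $A$ and $A^*$. Choose $u_0$ so that for
$|u|\le u_0$ the resulting map sends the ball of radius $8C_0$ into itself, with
Lipschitz constant at most $1/2$. Its fixed point is $A$. Every iterate has
charge $-1$ and depends only on the past.

By the implicit function theorem, $A\in\mathcal X$ is a smooth function of the
path, in the supremum norm, with bounds that are independent of $\hbar$. This
function commutes with translations in $t$. So a derivative in $t$ is one more
parameter derivative, and i) follows.

For a constant path, uniqueness makes $A$ constant, and then $\hbar$ drops out of
(\ref{field}). For a general path, $A^{W(t)}$ solves (\ref{field}) up to an error
$C\int\|K(r)\|\min(1,\hbar r)\,dr$, which tends to zero. The contraction property
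gives $A(t)-A^{W(t)}\to0$ uniformly. The derivatives converge by interpolation
with the bounds in i). This proves ii).

The first variation of $A$ solves the linearized equation. It is therefore a
uniformly convergent series of absolutely convergent iterated integrals of the
variation of the path. Dominated convergence proves iii).

\medskip\noindent{\bf The Heisenberg fields.}\quad
Let $A^R_j(s)=1_{s>-R}\,\bU_R(s)^*c_j\bU_R(s)$. The polynomial $i[W,c_k]$ has no
constant term, so Duhamel's formula gives
\[
A^R_j(s)=1_{s>-R}\,c(e^{ish_0}e_j)+\sum_k\int_0^\infty K_{jk}(r)\,
\big(i[W(\hbar(s-r)),c_k]\big)[A^R(s-r)]\,dr .
\]
The contraction argument applies without change to this equation, in the space of
bounded, piecewise continuous, operator valued functions of $s$. Since
$\|A_j^R\|\le1$, the function $A^R$ is the fixed point. For $R=\infty$, the fixed
point is $\op_sA(\hbar s)$.

The Neumann series and the iteration converge uniformly in $R$. Each of their
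finite stages converges pointwise in $s$ as $R\to\infty$, by dominated
convergence. This proves iv).\qed

\end{document}
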